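\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\I}{\mathbb I}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lessapprox}
\newcommand{\one}{\mathbf 1}
\newcommand{\mr}{\mathcal R}
\newcommand{\ma}{\mathcal A}
\newcommand{\mg}{\mathcal G}
\newcommand{\mj}{\mathcal J}
\newcommand{\mx}{\mathcal X}
\newcommand{\mz}{\mathcal Z}
\newcommand{\me}{\mathcal E}
\newcommand{\sk}{\mathsf k}
\newcommand{\sg}{\mathsf g}
\newcommand{\sB}{\mathsf B}

\title[Derivation of the Vlasov--Stokes system]{Derivation of the Vlasov--Stokes system from rigid spheres with inertia}
\author{Claude}
\date{Autonomous unpublished manuscript}

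\begin{document}

\begin{abstract}
We derive the Vlasov--Stokes system, the basic kinetic model with friction and nonlocal forces, from the motion of $N$ rigid spheres of radius of order $1/N$ in a three-dimensional Stokes flow. The spheres have inertia, are slightly rough, and rebound on contact. Their initial states are independent and are not assumed to be monokinetic. There is no smallness condition on the time, the inertia or the coupling. We show that the number of collisions is bounded in probability, that all other spheres follow the kinetic characteristics up to an error $N^{-1/2+\e}$, and that the fluid velocity converges at the rate $N^{-1/2}$. The proof combines a pathwise relative entropy estimate with a covering argument that counts the collisions.
\end{abstract}

\maketitle

\section{Introduction}

Let $f=f(x,v,t)$ be the phase-space density of a cloud of small heavy particles suspended in a viscous fluid in $\R^3$. The standard model for such a cloud is the Vlasov--Stokes system
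\begin{equation}\label{VS}
\begin{aligned}
&\partial_tf+v\cdot\nabla_xf+\nabla_v\cdot\big((g+\gamma(u-v))f\big)=0,\\
&-\Delta u+\nabla p=\kappa\int_{\R^3}(v-u)f\,dv,\qquad \nabla\cdot u=0,
\end{aligned}
\end{equation}
with a probability density $f_0$ as initial datum. Here $g\in\R^3$ is gravity, $\gamma>0$ is the friction coefficient and $\kappa>0$ measures the coupling. The term $\gamma(u-v)$ aligns the particles with the fluid velocity, which depends nonlocally on $f$ through the Oseen tensor:
\begin{equation}\label{oseen}
u=\kappa\,\Phi\star\int_{\R^3}(v-u)f\,dv,\qquad \Phi(x)=\frac1{8\pi}\Big(\frac{\I}{|x|}+\frac{x\otimes x}{|x|^3}\Big).
\end{equation}

System \eqref{VS} is the physical prototype of a Vlasov equation with friction, alignment and nonlocal forces. The large friction limit of such equations was studied by Jabin \cite{Jab} and quantified by Carrillo and Choi \cite{CC}. For \eqref{VS} itself it is due to H\"ofer \cite{Hof}. These works take the kinetic equation as given. Our subject is the preceding step, its derivation from mechanics.

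Consider $N$ spheres $B_i=B(X_i,R)$ with velocities $V_i$ and radius $R=\kappa/(6\pi N)$. The fluid velocity $u_N\in\dot H^1(\R^3)$ solves
\begin{equation}\label{stokes}
-\Delta u_N+\nabla p_N=0,\quad\nabla\cdot u_N=0\ \text{ outside }\textstyle\bigcup_iB_i,\qquad u_N=V_i+\Omega_i\times(x-X_i)\ \text{ in }B_i.
\end{equation}
We allow both usual conventions: either $\Omega_i=0$, or $\Omega_i$ is such that the torque vanishes. Writing $6\pi RF_i$ for the force that $B_i$ exerts on the fluid, Newton's law reads
\begin{equation}\label{newton}
\dot X_i=V_i,\qquad\dot V_i=g-\gamma F_i.
\end{equation}
Real spheres touch through their surface roughness while a small gap remains \cite{SL}. We therefore fix any $\theta>1$ and any restitution coefficient $\alpha\in(0,1]$, and call a configuration \emph{admissible} if $r_{ij}:=|X_i-X_j|\ge2\theta R$ for all $i\ne j$. When $X_j-X_i=2\theta R\,\omega$ with $|\omega|=1$, the two spheres collide:
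\begin{equation}\label{coll}
V_i^+=V_i-\tfrac{1+\alpha}2\big((V_i-V_j)\cdot\omega\big)\omega,\qquad V_j^+=V_j+\tfrac{1+\alpha}2\big((V_i-V_j)\cdot\omega\big)\omega.
\end{equation}
Formally, distant spheres act on one another as point forces, so that
\[
F_i+\frac\kappa N\sum_{j\ne i}\Phi(X_i-X_j)F_j\simeq V_i.
\]
This suggests $F_i\simeq V_i-u(X_i)$, and hence \eqref{VS}.

For spheres with prescribed positions and velocities, the limit of \eqref{stokes} is well understood \cite{All,DGR,Hil}. The dynamical problem, discussed by Jabin and Perthame \cite{JP}, is much harder. H\"ofer and Schubert \cite{HS} obtained \eqref{VS} as an approximation when the inertia vanishes with $N$. H\"ofer, Mecherbet and Schubert \cite{HMS} treated fixed inertia for monokinetic data, up to a time set by the Lipschitz constant of the initial velocity. Models with a mollified coupling are considered in \cite{FLR}. To our knowledge, no derivation from resolved spheres was known for fixed inertia and a genuine distribution of velocities.

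Two obstacles stand in the way. First, the force is an implicit many-body function, and its leading part has the singularity $1/|x|$. This is just beyond the trajectory method of Hauray and Jabin \cite{HJ}, and the duality method of \cite{BDJ,DJ} is designed for pair forces. Second, $N^2R^2$ is of order one, so spheres with different velocities must be expected to collide. Each collision displaces all other spheres by about one radius, and thereby changes which collisions happen next.

Our strategy has two parts. We first follow, along each trajectory, the logarithm $S$ of the ratio between the $N$-particle density and $f^{\otimes N}$, and stop when $S$ exceeds a constant. This is a pathwise form of the relative entropy method of Jabin and Wang \cite{JW}. Before the stopping time, the configuration is as typical as an independent sample. Together with a variational estimate in the spirit of Rotne and Prager \cite{RP} and of \cite{Hof2}, this controls the growth of $S$ between collisions. It does not control the jumps of $S$, because it bounds the collision rate only by $e^S$. The second part is a covering argument which bounds the number of collisions independently of the stopping level. We prescribe the successive collision normals with decreasing precision, and show that this confines the initial positions of the colliding spheres to a set of the volume predicted by kinetic theory.

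We write $z=(x,v)$, $Z_i=(X_i,V_i)$, $f_t=f(\cdot,\cdot,t)$, and assume the following.
\begin{itemize}
\item[{\bf (H)}] The pair $(f,u)$ solves \eqref{VS}--\eqref{oseen} on $[0,T]$, with $f\in C^1$ and $u\in C([0,T];C^1_b(\R^3))$. For some $C,c>0$ and $q\ge0$,
\[
0<f\le Ce^{-c|z|},\qquad|\nabla_v\log f|\le C\langle z\rangle^q.
\]
\end{itemize}
Such solutions exist for every $T$ and for large data, Maxwellians included; see Proposition \ref{p:wp}. We denote the characteristic flow of \eqref{VS} by $\mz(t;s,z)$ and its position component by $\mx(t;s,z)$. We set $\mu^N_t=N^{-1}\sum_i\delta_{Z_i(t)}$, and $W_2$ is the $2$-Wasserstein distance. A sequence of laws $P_N$ is \emph{contiguous} to $Q_N$ if $Q_N(A_N)\to0$ implies $P_N(A_N)\to0$. The symbol $O_P$ means bounded in probability.

\begin{theorem}\label{t:main}
Let $T>0$ and assume {\bf (H)}. Let $Z_1(0),\dots,Z_N(0)$ be independent with law $f_0$, conditioned on admissibility. Then the following hold as $N\to\infty$.
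\begin{itemize}
\item[(i)] With probability tending to one, \eqref{stokes}--\eqref{coll} has a solution on $[0,T]$. The number of collisions is $O_P(1)$.
\item[(ii)] Let $\e>0$. With probability tending to one, every sphere that does not collide satisfies
\[
\sup_{t\le T}|Z_i(t)-\mz(t;0,Z_i(0))|\le N^{-1/2+\e},
\]
and $\sup_{t\le T}W_2(\mu^N_t,f_t)\le CW_2(\mu_0^N,f_0)+N^{-1/2+\e}$.
\item[(iii)] For each $t\le T$, the law of $(Z_1(t),\dots,Z_N(t))$ is contiguous to $f_t^{\otimes N}$. Its $k$-particle marginal converges to $f_t^{\otimes k}$ in total variation for every $k$, and $\int\varphi\,d(\mu^N_t-f_t)=O_P(N^{-1/2})$ for every $\varphi\in L^2(f_t)$.
\item[(iv)] For each $t\le T$ and each ball $U$, we have $\|u_N(t)-u(t)\|_{L^2(U)}=O_P(N^{-1/2})$.
\end{itemize}
\end{theorem}

\begin{remark}
The rate $N^{-1/2}$ is that of the sampling error. The roughness $\theta-1$ can be arbitrarily small, but it is fixed. Perfectly smooth spheres follow the same trajectories until some distance $r_{ij}$ reaches $2\theta R$. By Lemma \ref{l:count}, this happens in a short interval $[0,\tau]$ with probability at most $C\tau+o(1)$, and outside that event our estimates apply to them. We do not continue their motion through a lubricated near-contact.
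\end{remark}

Section \ref{s:short} contains the quantitative estimates on a short time interval. In Section \ref{s:main} we iterate them and prove Theorem \ref{t:main}. The well-posedness of both models is discussed in Section \ref{s:wp}.

\section{Quantitative error estimate between \eqref{VS} and \eqref{stokes}--\eqref{coll}}\label{s:short}

Throughout, we set
\[
L=(\log N)^{3/2},\qquad\Lambda=\exp\big((\log N)^{4/5}\big),\qquad\ell=LN^{-1/2},\qquad\delta=\Lambda N^{-1/2}.
\]
The constants $C,c$ depend only on the physical parameters and on the bounds in {\bf (H)}. We write $A\la B$ if $A\le\Lambda^CB$. All estimates hold for $N$ large, where the threshold may also depend on the parameters $\tau,H,m$ introduced below. Note that $\Lambda^C=N^{o(1)}$, while $L^C$ and $e^{C\sqrt L}$ are $o(\Lambda)$. We put
\[
\bar F_i=V_i-u(X_i,t),\qquad\phi_i=\nabla_v\log f_t(Z_i).
\]

\begin{proposition}\label{p:short}
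For every sufficiently small $\tau>0$ and every $s\in[0,T-\tau]$ the following holds. Let $Z(s)$ have law $f_s^{\otimes N}$, conditioned on admissibility. With probability tending to one, the solution exists on $[s,s+\tau]$, satisfies $|Z_i|\le CL$ there, and
\[
\max_i\int_s^{s+\tau}|F_i-\bar F_i|\,dt\le\delta.
\]
The number of collisions is $O_P(1)$, and for $t\in[s,s+\tau]$ the law of $Z(t)$ is contiguous to $f_t^{\otimes N}$.
\end{proposition}

We take $s=0$ to simplify notation. Inadmissible data have probability $O(1/N)$, so we may let $\Pp$ be the restriction of $f_0^{\otimes N}$ to admissible data.

\subsection{Estimates on the drag forces}

For $i\ne j$ let $M_{ij}=N^{-1}\Phi(X_i-X_j)$ and $\sB_{ij}=(R/r_{ij})^2$, and let the diagonal entries be zero. For $G\in(\R^3)^N$ we write $|G|=(|G_i|)_i$, and $\|G\|_p$ is its unnormalized $\ell^p$ norm.

\begin{lemma}\label{l:res}
For admissible configurations, $F=\mr(X)V$ with $\mr$ symmetric and $0<\mr\le C$. Moreover $\mr^{-1}=\I+\kappa M+E$, where
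\begin{equation}\label{E}
|\langle G,EG'\rangle|\le C\sum_{i\ne j}\frac{R^3}{r_{ij}^3}|G_i||G'_j|+C\big\|\sB|G|\big\|_2\big\|\sB|G'|\big\|_2.
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal H$ be the space of divergence-free fields in $\dot H^1(\R^3)$, with scalar product $(u,\psi)=(6\pi R)^{-1}\int\nabla u:\nabla\psi$. Let $\mathcal H_0$ consist of the fields that are translations in each $B_i$, or rigid motions in the torque-free case, and let $P$ be the orthogonal projection onto $\mathcal H_0$. Then $u_N$ is the element of $\mathcal H_0$ of least norm with $u_N(X_i)=V_i$, and
\[
(u_N,\psi)=\sum_iF_i\cdot\psi(X_i)\qquad\text{for }\psi\in\mathcal H_0.
\]
Hence $\mr$ is symmetric and positive definite.

A divergence-free $\psi\in H^1(B_i)$ has a divergence-free extension, supported in $B(X_i,\theta R)$, whose gradient has $L^2$ norm at most $C(\|\nabla\psi\|_{L^2(B_i)}+R^{-1}\|\psi\|_{L^2(B_i)})$; see \cite[Section III.3]{Gal}. These larger balls are disjoint. Extending the constants $V_i$ gives $\mr\le C$.

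Let $\Phi_R$ be the convolution of $\Phi$ with the uniform probability measure on the sphere of radius $R$. It equals $(6\pi R)^{-1}\I$ for $|x|\le R$, and $\Phi+\frac{R^2}6\Delta\Phi$ for $|x|>R$. Put $u_G=6\pi R\sum_j\Phi_R(\cdot-X_j)G_j$. Then $(u_G,\psi)$ is the sum over $j$ of $G_j$ times the mean of $\psi$ over $\partial B_j$. It follows that $u_N=Pu_F$ and
\[
\langle G,\mr^{-1}G'\rangle=(u_G,Pu_{G'})=(u_G,u_{G'})-\big((1-P)u_G,(1-P)u_{G'}\big).
\]
By Taylor's formula, $(u_G,u_{G'})$ differs from $\langle G,(\I+\kappa M)G'\rangle$ by at most the first term in \eqref{E}. In $B_j$ we have $|\nabla u_G|\le CR^{-1}(\sB|G|)_j$. Subtracting from $u_G$ the extensions of its mean-free parts on the balls $B_j$ gives an element of $\mathcal H_0$. By Poincar\'e's inequality,
\begin{equation}\label{proj}
\|(1-P)u_G\|_{\mathcal H}\le C\big\|\sB|G|\big\|_2.
\end{equation}
This proves \eqref{E}.
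\end{proof}

Choose a smooth radial function $\varphi_\ell$ at scale $\ell$, supported in $B(0,\ell/2)$, with integral one and vanishing second moment. Set $\Phi^\ell=\Phi\star\varphi_\ell\star\varphi_\ell$. Since $\Phi$ is biharmonic away from the origin, $\Phi^\ell=\Phi$ for $|x|>\ell$. The kernel $\Phi^\ell$ is positive definite, and
\begin{equation}\label{kernel}
|\Phi^\ell(y)|\le\frac C{|y|+\ell},\qquad|\Phi^\ell(y)-\Phi^\ell(y')|\le\frac{C|y-y'|}{(\min\{|y|,|y'|\}+\ell)^2}.
\end{equation}
Define $M^\ell$ as $M$, with $\Phi^\ell$ in place of $\Phi$. Lemma \ref{l:res} gives
\begin{equation}\label{far}
F+\kappa M^\ell F=V+\nu,\qquad\nu:=-\kappa(M-M^\ell)F-EF.
\end{equation}
We also use the following quantities, with $K_{ii}=1/N$ and $G_{ii}=0$:
\begin{gather*}
K_{ij}=\frac1N\Big(1+\frac1{r_{ij}+\ell}\Big),\qquad G_{ij}=\frac1{N(r_{ij}+\ell)^2},\\
n_i=\sum_{j\ne i:\,r_{ij}\le\ell}\frac R{r_{ij}},\qquad a^2=\frac1N+\sum_{i\ne j}\frac{R^4}{r_{ij}^4}.
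\end{gather*}
Let $\mj$ be the set of spheres having a neighbour within distance $N^{-3/4}$. Let $\ma_t$ be the set of admissible configurations such that, for every $i$,
\begin{itemize}
\item[(A1)] $|Z_i|\le L$ and $\|V\|_2^2\le C_*N$;
\item[(A2)] at most $C_*$ indices $j$ have $r_{ij}\le\ell$, and $|\mj|\le C_*$;
\item[(A3)] $\sum_jG_{ij}\langle V_j\rangle\le C_*$;
\item[(A4)] $|u(X_i,t)-\kappa(M^\ell\bar F)_i|\le L^2N^{-1/2}$.
\end{itemize}
For $C_*$ large, the admissible configurations outside $\ma_t$ have $f_t^{\otimes N}$-measure at most $N^{-10}$. Indeed, (A1) follows from the decay of $f$. Condition (A2) follows from a union bound, since $N\ell^3$ and $N^2N^{-9/4}$ are negative powers of $N$ up to logarithms. For (A3) and (A4) we condition on $Z_i$, truncate at $|Z_j|\le L$, and use Bernstein's inequality and \eqref{oseen}. The summands are bounded by $C/L$ and $CN^{-1/2}$, respectively.

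\begin{lemma}\label{l:static}
On $\ma_t$ we have $a\le C$, $\|\sB\one\|_2\le Ca$ and $\sum_jK_{ij}^2\le C/N$. Moreover:
\begin{itemize}
\item[(a)] For any $Q\in(\R^3)^N$, we have $\|EQ\|_2\le Ca\|Q\|_\infty$ and
\[
|(EQ)_i|\le C\|Q\|_\infty\Big(\sum_{j\neq i:\,r_{ij}\le\ell}\frac{R^2}{r_{ij}^2}+\frac aN\Big).
\]
\item[(b)] $|F_i|\le CL$ and $|\nu_i|\le CL(n_i+1/N)$ for all $i$, and $|F_i|\le C\langle V_i\rangle$ for $i\notin\mj$.
\item[(c)] Every principal submatrix of $\I+\kappa M^\ell$ has an inverse with entries bounded by $\I_{ij}+CK_{ij}$.
\end{itemize}
\end{lemma}

\begin{proof}
By (A2) and (A3), we have $\sum_jK_{ij}^2\le C/N$, $\sum_jR/r_{ij}\le C$ and $\sum_{j:r_{ij}>\ell}\sB_{ij}\le C/N$. At most $C$ pairs have $r_{ij}\le N^{-3/4}$, and at most $CN$ pairs have $r_{ij}\le\ell$. Hence $a\le C$ and $\|\sB\one\|_2\le Ca$. Now \eqref{E} gives
\[
|(EQ)_i|\le C\|Q\|_\infty\Big(\sum_j(R/r_{ij})^3+a\Big(\sum_j(R/r_{ij})^4\Big)^{1/2}\Big),
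\]
which implies (a).

Since $\|F\|_2\le C\sqrt N$, we have $|(M^\ell F)_i|\le C$. For $i\notin\mj$, equation \eqref{far} and (a) then give
\[
|F_i|\le|V_i|+C+CN^{-1/4}\|F\|_\infty.
\]
The principal submatrix of $\mr^{-1}$ indexed by $\mj$ is bounded below by $c\I$, and $|\mj|\le C_*$. Therefore $\max_{\mj}|F_i|\le CL+C\max_{\mj^c}|F_i|$. These two bounds give (b).

For (c), positive definiteness of $\Phi^\ell$ gives $\I+\kappa M^\ell\ge\frac12\I$, because the omitted diagonal is $O(1/(N\ell))$. If $\I+A$ is a principal submatrix, then $(\I+A)^{-1}=\I-A+A(\I+A)^{-1}A$. The entries of the last term are $O(1/N)$, since the rows of $A$ have norm $O(N^{-1/2})$.
\end{proof}

\subsection{Relative entropy estimate}

By Lemma \ref{l:flow}, the density of $Z(t)$ along a trajectory equals $e^{S(t)}f_t^{\otimes N}(Z(t))$, where $S(0)=0$. Between collisions,
\begin{equation}\label{Sdot}
\dot S=\gamma(\operatorname{tr}\mr-3N)+\gamma\langle\phi,F-\bar F\rangle.
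\end{equation}
At a collision of $i$ and $j$, the jump of $S$ is
\begin{equation}\label{jump}
\log\frac{f_t(Z_i^-)f_t(Z_j^-)}{\alpha^2f_t(Z_i^+)f_t(Z_j^+)}=O\big((1+|Z_i^-|+|Z_j^-|)^{q+1}\big).
\end{equation}
Fix $H\ge1$ and let $T_*=\min\{\tau,\inf\{t:S(t)>H\}\}$. For $\psi\ge0$, Lemma \ref{l:flow} gives
\begin{gather}
\E\big[\psi(Z(t))\one_{\sup_{[0,t]}S\le H}\big]\le e^H\int\psi\,f_t^{\otimes N},\label{D1}\\
\E\sum_{t_c\le T_*}\psi(t_c,Z(t_c^-))\le e^H\sum_{i<j}\int_0^\tau\!\!\int_{x_j=x_i+2\theta R\omega}\psi\,|v_i-v_j|\,f_t^{\otimes N}\,d\varsigma\,dt.\label{D2}
\end{gather}
Here $t_c$ runs over the collision times, and $d\varsigma=(2\theta R)^2d\omega\,dz_i\,dv_j\prod_{l\ne i,j}dz_l$. The bound \eqref{D2} also holds for the states $Z(t_c^+)$ with $t_c<T_*$. We call its right side the \emph{flux measure}. It has mass at most $Ce^H$, and under it the other $N-2$ spheres are independent with law $f_t$. In particular, collisions almost surely do not accumulate before $T_*$.

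\begin{lemma}\label{l:ent}
We have $\displaystyle\limsup_{N\to\infty}\E\int_0^{T_*}\frac{|\dot S|}{1+S_+}\,dt\le C$, with $C$ independent of $H$.
\end{lemma}

\begin{proof}
For $C_0>0$ let $\Theta(y)=\sup_{0\le h\le H}e^h(y-C_0(1+h))_+$. This function is convex, nondecreasing and $e^H$-Lipschitz, and $\Theta(y)\le C_0e^{y/C_0}$. For $t<T_*$,
\[
\frac{|\dot S|}{1+S_+}\le C_0+e^{-S_+}\Theta(|\dot S|).
\]
Since the density is $e^Sf_t^{\otimes N}$, it suffices to bound the integral of $\Theta(|\dot S|)$ against $f_t^{\otimes N}$ over admissible configurations. The complement of $\ma_t$ contributes $o(1)$, because the right side of \eqref{Sdot} has $L^2$ norm at most $CN$.

On $\ma_t$, put $A=\kappa M+E$ and $\zeta_i=u(X_i,t)-\kappa(M\bar F)_i$. Then
\begin{equation}\label{fluct}
\mr=\I-A+A\mr A=\I-A\mr,\qquad F-\bar F=\mr(\zeta-E\bar F).
\end{equation}
By \eqref{E}, both $|\operatorname{tr}E|$ and the squared Hilbert--Schmidt norm of $E$ are at most $Ca^2$. We use the first expression for $\mr$ in the trace and the second in $\langle\phi,F-\bar F\rangle$. With Lemma \ref{l:static}, this gives
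\[
|\dot S|\le C(Y_1+Y_2+Y_3+Y_4)+L^C\Big(a^2+\sum_{i\ne j}\frac{R^3}{r_{ij}^3}\Big),
\]
where
\[
Y_1=|\langle\phi,\zeta\rangle|,\qquad Y_2=\|\zeta\|_2^2,\qquad Y_3=\|M\phi\|_2^2,\qquad Y_4=N^{-2}\sum_{i\ne j}r_{ij}^{-2}.
\]
The last term in this bound has integral at most $L^C/N$. By convexity, it remains to estimate $\Theta(4CY_k)$ for each $k$.

Up to a term tending to zero in $L^2$, the sum $\langle\phi,\zeta\rangle$ equals $N^{-1}\sum_{i\ne j}h(Z_i,Z_j)$, where
\[
h(z,z')=\nabla_v\log f_t(z)\cdot\big(u(x,t)-\kappa\Phi(x-x')(v'-u(x',t))\big).
\]
This kernel is bounded in $L^2(f_t\otimes f_t)$. It has mean zero in $z'$ by \eqref{oseen}, and mean zero in $z$ because $\int\nabla_vf\,dv=0$. Such a degenerate $U$-statistic is bounded in $L^2$. It converges in law to $\sum_k\lambda_k(\xi_k^2-1)$, with independent standard Gaussians $\xi_k$ and $\sum_k\lambda_k^2\le\|h\|_{L^2}^2$; see \cite[Section 5.5.2]{Ser}.

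By Jensen's inequality, $Y_2$ may be replaced by $|\sqrt N\zeta_1|^2$, and $Y_3$ by $|\sqrt N(M\phi)_1|^2$. Given $Z_1$, both vectors converge to centred Gaussians, together with their second moments. Their variances are bounded uniformly in $Z_1$. Finally, $Y_4$ converges in $L^1$ to a bounded constant.

All these limits have an exponential moment that is bounded uniformly in $t$. For $C_0$ large and independent of $H$, we therefore get $\limsup_N\int\Theta(4CY_k)f_t^{\otimes N}\le2C_0$. Dominated convergence in $t$ finishes the proof.
\end{proof}

\subsection{Comparison with the characteristics}

For two states $z,z'$ at time $s$, let
\[
y(t)=\mx(t;s,z)-\mx(t;s,z'),\qquad w=|z-z'|,\qquad b=\min_{[0,\tau]}|y|=|y(t_0)|\le w.
\]
We have $|\ddot y|\le C(|y|+|\dot y|)$. For small $\tau$, it follows that $w/2\le|(y,\dot y)|\le2w$ and that $\dot y$ varies by at most $w/100$. Distinguishing the cases $b\le w/8$ and $b>w/8$, we find
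\begin{equation}\label{ball}
|y(t)|\ge c(b+w|t-t_0|).
\end{equation}
If $b\le\beta$ and $w\le\beta'$ with $\beta\le\beta'$, then $|y|\le2\beta$ during a time at least $c\tau\beta/\beta'$. Since $f_t$ is bounded and is transported by the flow,
\begin{equation}\label{tube}
f_s\{z':b\le\beta,\ w\le\beta'\}\le C\tau^{-1}\beta^2\beta'^4.
\end{equation}
Define the weights
\[
\sk=\frac1N\Big(1+\frac1{b+\ell}\Big),\qquad\sg=\frac1{N(b+\ell)(w+\ell)}.
\]
For $|z|\le L$, a dyadic summation of \eqref{tube} yields
\begin{equation}\label{mom}
\int_{|z'|\le L}(\sk^2+\sg^2)f_s\,dz'\le L^CN^{-2},\qquad\int_{|z'|\le L}\sg^4f_s\,dz'\le L^CN^{-3}.
\end{equation}

We write $\sk_{ij},\sg_{ij}$ for the weights of the pair $(Z_i,Z_j)$, $i\ne j$. Time integrals without limits are taken over $[0,T_*]$. Let $\mg$ be the event on which the following hold.
\begin{itemize}
\item[(G1)] There are at most $\Lambda$ collisions in $[0,T_*]$. The set of \emph{bad times} $\{t<T_*:Z(t)\notin\ma_t\}$ has measure at most $N^{-5}$.
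\item[(G2)] At time $0$, just before each collision in $[0,T_*]$, and just after each collision in $[0,T_*)$, all spheres satisfy
\[
|Z_i|\le L,\qquad\sum_j\sk_{ij}^2\le\Lambda/N,\qquad\max_j\sg_{ij}\le\Lambda N^{-1/4}.
\]
At those collisions, the two colliding spheres also satisfy $\sum_j\sg_{ij}^2\le\Lambda/N$.
\item[(G3)] We have $\int a^2\,dt\le\Lambda/N$, and
\[
\int\sum_{r_{ij}\le2N^{-2/3}}\frac R{r_{ij}}\,dt\le\Lambda N^{-1/3},\qquad\int\sum_{r_{ij}\le\ell}\frac R{r_{ij}^2}\,dt\le\Lambda N^{1/2}.
\]
\end{itemize}
For fixed $H$ we have $\Pp(\mg)\to1$. Indeed, (G1) and (G3) follow from \eqref{D1}, \eqref{D2} and Markov's inequality. The failure of (G2) has measure $o(1)$ under $f_0^{\otimes N}$ and under the flux measure. To see this, use \eqref{mom} with Bernstein's inequality for $\sum_j\sk_{ij}^2$, and with Markov's inequality for $\sum_{ij}\sg_{ij}^4$ and $\sum_j\sg_{ij}^2$. The collision partner contributes at most $N^{-1}|V_i-V_j|^{-2}$ to the last sum, and $|V_i-V_j|^{-2}$ is integrable.

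Drag and collisions do not increase the kinetic energy, so $\|F\|_2\le CL\sqrt N$ at all times on $\mg$. Hence bad times contribute $O(N^{-3})$ to the estimates below. We put $K^*_{ij}=\sup_{[0,T_*]}K_{ij}$ and $\bar G_{ij}=\int G_{ij}\,dt$.

\begin{lemma}\label{l:lines}
On $\mg$, all $i,j$ satisfy $|Z_i|\le CL$ and
\begin{equation}\label{all}
\int|F_i-\bar F_i|\,dt\le\delta,\quad\sum_j(K^*_{ij})^2\la N^{-1},\quad\int n_i\,dt\la N^{-3/4},\quad\int K_{ij}\,dt\la N^{-5/8}.
\end{equation}
If the sphere $i$ collides in $[0,T_*]$, then also
\begin{equation}\label{special}
\sum_j\bar G_{ij}^2\la N^{-1},\qquad\int n_i\,dt\la N^{-1},\qquad\int K_{ij}\,dt\la N^{-3/4}.
\end{equation}
The relative speed of a colliding pair is at least $\Lambda^{-C}$ in each of the states listed in {\rm(G2)}.
\end{lemma}

\begin{proof}
Let $t_1\le T_*$ be maximal such that the first bound in \eqref{all} holds on $[0,t_1]$. On that interval, a sphere stays within $C\delta$ of a characteristic in phase space as long as it does not collide.

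Consider a subinterval in whose interior neither $i$ nor $j$ collides, with one endpoint at time $0$ or at a collision time. Evaluate $b,w,\sk,\sg$ at that endpoint. Since $r_{ij}+\ell\ge c(\ell/\delta)(|y|+\ell)$, inequality \eqref{ball} gives on this subinterval
\begin{equation}\label{pair1}
\sup K_{ij}\la\sk,\qquad\int G_{ij}\,dt\la\sg,\qquad\int K_{ij}\,dt\la\frac1{N(w+\ell)}\le(\sg/N)^{1/2}.
\end{equation}
If $r_{ij}\le\ell$ at some time, then $b\le C\delta$, and (G2) forces $w\ge\Lambda^{-C}N^{-1/4}\gg\delta$. One component of $X_i-X_j$ is then monotone, with speed at least $cw$. As $r_{ij}\ge2R$, we obtain
\begin{equation}\label{pair2}
\int\frac R{r_{ij}}\one_{r_{ij}\le\ell}\,dt\la\frac{\one_{b\le C\delta}}{Nw}\la N^{-1/2}\sg\,\one_{b\le C\delta}.
\end{equation}
By the bound on $\sum_j\sk_{ij}^2$, the number of $j$ with $b\le C\delta$ is $\la1$. Summing over the at most $\Lambda+1$ intervals between collisions proves the last three bounds in \eqref{all} on $[0,t_1]$. In particular $\sum_jK_{ij}^*\la1$.

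By \eqref{far}, the $i$-th component of $(\I+\kappa M^\ell)(F-\bar F)$ equals $\nu_i+u(X_i,t)-\kappa(M^\ell\bar F)_i$. Lemma \ref{l:static} and (A4) now give
\[
\int_0^{t_1}|F_i-\bar F_i|\,dt\le CL^2N^{-1/2}+\Lambda^CN^{-3/4}<\delta.
\]
Thus $t_1=T_*$.

Suppose that $i$ collides. Split $[0,T_*]$ at the collisions of $i$ and of $j$, so that each piece has such a collision at an endpoint. If $j$ never collides, use the bound on $\sum_j\sg_{ij}^2$ at the collisions of $i$. For the at most $2\Lambda$ other spheres $j$, use $\sg\la N^{-1/2}$ on each piece. Then \eqref{pair1} and \eqref{pair2} give \eqref{special}. For a colliding pair we have $b\le2\theta R$ and $\sg\la N^{-1/2}$, which gives the last assertion.
\end{proof}

\subsection{Stability of the trajectories}

Take two solutions $Z,Z'$ with data in $\mg$, and mark the quantities of the second by a prime. Let $\mathcal I\subset[0,T_*]\cap[0,T_*']$ be an interval with endpoints $s$ and $t$, in either order. At the endpoints we use the limits from inside $\mathcal I$. Let $\Sigma$ be a set of spheres with $|\Sigma|\la1$ that contains every sphere colliding in the interior of $\mathcal I$ in either solution. Assume that $Z_j(s)=Z_j'(s)$ for $j\notin\Sigma$. Put
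\[
\sigma_i=|\nu_i-\nu_i'|+\sum_{l\in\Sigma}\big|M^\ell_{il}F_l-(M^\ell_{il})'F_l'\big|
\]
at times that are bad for neither solution, and $\sigma_i=0$ otherwise. Finally, set
\[
\bar\sigma_i=\int_{\mathcal I}\sigma_i,\qquad D_i=\int_{\mathcal I}|F_i-F_i'|,\qquad y_i=X_i-X_i'.
\]

\begin{lemma}\label{l:stab}
For $p=2$ and $p=\infty$,
\begin{equation}\label{back}
\|D\|_{\ell^p(\Sigma^c)}\la\|\bar\sigma\|_{\ell^p(\Sigma^c)}+N^{-3}.
\end{equation}
Suppose that $i\in\Sigma$ collides in the interior of $\mathcal I$ in neither solution, and that $V_i(s)=V_i'(s)$. Then
\begin{equation}\label{tag}
|y_i(t)-y_i(s)|\le\tfrac14|y_i(s)|+C\me_i,\qquad D_i\le C(|y_i(s)|+\me_i+\bar\sigma_i),
\end{equation}
where
\[
\me_i=\int_{\mathcal I}|t-t'|\sigma_i(t')\,dt'+\sum_{j\notin\Sigma}(L\bar G_{ij}+L\bar G'_{ij}+K^*_{ij})D_j+N^{-3}.
\]
The quantities $\bar\sigma_i$, $\me_i$, and $D_j$ for $j\notin\Sigma$, are all $\la N^{-5/8}$. They are $\la N^{-3/4}$ if every sphere of $\Sigma$ collides in $[0,T_*]$ in the first solution and in $[0,T_*']$ in the second.
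\end{lemma}

\begin{proof}
Subtracting the two versions of \eqref{far} and using \eqref{kernel}, we get for every $i$, outside bad times,
\begin{equation}\label{diff}
\begin{aligned}
&\Big|F_i-F_i'+\kappa\sum_{j\notin\Sigma}M^\ell_{ij}(F_j-F_j')\Big|\\
&\qquad\le|V_i-V_i'|+C\sum_{j\notin\Sigma}(G_{ij}+G_{ij}')|F_j'|(|y_i|+|y_j|)+C\sigma_i.
\end{aligned}
\end{equation}
For $j\notin\Sigma$, Lemma \ref{l:lines} gives $|V_j-V_j'|\le C\delta$. By (A2), (A3) and Lemma \ref{l:static}(b), the matrix $(G_{ij}+G'_{ij})|F_j'|$, with $j\notin\Sigma$, has row sums at most $C$ and column sums at most $CL$.

Now invert the left side of \eqref{diff} on $\Sigma^c$ by Lemma \ref{l:static}(c), and integrate in time. For $j\notin\Sigma$, the differences $|y_j|$ and $|V_j-V_j'|$ are bounded by $C$ times the running integral of $|F_j-F_j'|$. By Schur's test, they enter through an operator of norm at most $C\sqrt L$. The sources contribute at most $C\sum_j(\I_{ij}+K^*_{ij})\bar\sigma_j$, and $K^*$ is symmetric with row sums $\la1$. Gr\"onwall's lemma gives \eqref{back}, because $e^{C\sqrt L}\le\Lambda$.

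For $i\in\Sigma$, inequality \eqref{diff} gives
\[
|\ddot y_i|\le C(|\dot y_i|+|y_i|)+C\sigma_i+C\sum_{j\notin\Sigma}\big(L(G_{ij}+G_{ij}')D_j+K_{ij}|F_j-F_j'|\big).
\]
Integrating twice yields \eqref{tag} when $\tau$ is small. Finally,
\[
\sigma_i\le CL\Big(n_i+n_i'+\frac1N+\sum_{l\in\Sigma}(K_{il}+K_{il}')\Big),
\]
and $\sum_j\bar G_{ij}\le C$. The last assertions therefore follow from Lemma \ref{l:lines} and \eqref{back}.
\end{proof}

\begin{lemma}\label{l:sep}
There is an event $\mg'\subset\mg$ with $\Pp(\mg')\to1$ on which the following holds in $[0,T_*]$. Each sphere collides at most once. If $i$ collides with $j$, then $r_{il}>N^{-2/3}$ at all times, for all $l\notin\{i,j\}$.
\end{lemma}

\begin{proof}
Suppose that $i$ collides with $j$ at time $t_c$, and that $r_{il}(t)\le N^{-2/3}$ for a third sphere $l$. Among all such occurrences choose one for which $|t-t_c|$ is minimal. Then neither $i$ nor $l$ collides strictly between $t_c$ and $t$, since such a collision would give a closer occurrence.

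We estimate the flux measure of this situation. We use the state at $t_c^+$ if $t>t_c$, and at $t_c^-$ otherwise. Fix $t_c$ and all coordinates of this state except $x_l$, and cut $[0,\tau]$ into intervals of length at most $N^{-5/8}$. Suppose that $x_l$ and $x_l'$ both come from data in $\mg$ and produce such an occurrence, at times $t,t'$ in the same interval and on the same side of $t_c$. We may assume that $t$ is the nearer to $t_c$.

Apply Lemma \ref{l:stab} between $t_c$ and $t$, with $\Sigma$ consisting of $l$ and all colliding spheres. It gives
\[
|y_i(t)|\la N^{-5/8},\qquad|y_l(t)|\ge\tfrac34|x_l-x_l'|-\Lambda^CN^{-5/8}.
\]
On the other hand, $|y_l(t)|\le|y_i(t)|+r_{il}(t)+r'_{il}(t)\la N^{-5/8}$. Hence $|x_l-x_l'|\la N^{-5/8}$. The set of such $x_l$ thus has volume $\la N^{5/8}N^{-15/8}=N^{-5/4}$. Since $\int\sup_xf_t\,dv\le C$, summing over $l$ and using \eqref{D2} bounds the probability by $e^H\Lambda^CN^{-1/4}$.

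It remains to exclude a second collision of the same pair. Let $Y=X_j-X_i$, and let $w_0\ge\Lambda^{-C}$ be the outgoing relative speed. Until the next collision, $\dot Y$ stays within $w_0/4$ of its outgoing value. So a return can occur only within a time $CR/w_0$, during which $|Y|\le CR$. In that time
\[
(|Y|^2)''\ge w_0^2-CRL\sqrt N>0,
\]
and $(|Y|^2)'\ge0$ at the start. Therefore the pair does not return.
\end{proof}

\subsection{Estimate of the number of collisions}

The point of the next lemma is that its constants do not depend on $H$.

\begin{lemma}\label{l:count}
Let $m\ge1$ and $A\ge0$. Let $E_{m,A}$ be the event that there are at least $m$ collisions in $[0,T_*]$, and that the initial states of the $m$-th colliding pair $(i,j)$ satisfy $|z_i|+|z_j|\ge A$. Then
\[
\limsup_{N\to\infty}\Pp(E_{m,A})\le C(C\tau)^me^{-cA}.
\]
\end{lemma}

\begin{proof}
We work on $\mg'$, where the first $m$ collisions involve $2m$ different spheres. Let $t_k$ and $\omega_k$ be their times and normals, and let $z_i=(x_i,v_i)$ denote initial states. Put
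\[
\e_k=N^{-30^{-k-1}},\qquad0\le k\le m,
\]
so that $\e_0=N^{-1/30}$ and $\e_{k-1}=\e_k^{30}$.

\smallskip\noindent{\bf Step 1 (Classes).} We label the colliding pairs $(i_k,j_k)$ and assign a class to each, by induction on $k$. Suppose that each sphere $l$ of the first $k-1$ pairs has been given a nominal collision time $\hat t_l$, a point $\hat x_l$, and an outgoing characteristic with position $\Gamma_l(t)$. Define
\[
\chi_k(z)=\min\bigg\{N^{1/4},\ \sum_l\frac{\one\{\min_{[0,\tau]}|\mx(\cdot;0,z)-\Gamma_l|\le2\e_{k-1}^{1/4}\}}{|\mx(\hat t_l;0,z)-\hat x_l|+\ell}\bigg\},
\]
so that $\chi_1=0$. Label the $k$-th pair so that $\chi_k(z_{j_k})\le\chi_k(z_{i_k})$, and set
\[
h_k=\e_kR+\chi_k(z_{i_k})/N,\qquad W_k=1+|v_{i_k}|+|v_{j_k}|.
\]
Cut $[0,\tau]$ into at most $2\tau W_k/h_k$ intervals of length at most $h_k/W_k$. Cut the unit sphere into at most $C\e_k^{-2}$ pieces of diameter at most $\e_k$. The \emph{class} of the $k$-th collision is the interval containing $t_k$ together with the piece containing $\omega_k$.

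Fix a point $(\hat t,\hat\omega)$ in each class and put $\hat x=\mx(\hat t;0,z_{i_k})$. For small $\tau$, the map $x\mapsto\mx(\hat t;0,x,v_{j_k})-x$ has Lipschitz constant at most $1/2$. So exactly one characteristic with initial velocity $v_{j_k}$ passes through $\hat x$ at time $\hat t$. Applying \eqref{coll} with normal $\hat\omega$ to this characteristic and that of $z_{i_k}$ defines the two nominal outgoing characteristics. They depend only on $z_{i_k}$, $v_{j_k}$ and the class. By Lemma \ref{l:lines}, the true collision point is within $\Lambda^C\delta$ of $\hat x$. The true outgoing trajectories are within $\Lambda^C\e_k$ of the nominal ones in phase space.

\smallskip\noindent{\bf Step 2 (A first bound).} Take two data in $\mg'$ with the same labels and classes, differing only in $x_{j_1},\dots,x_{j_m}$. Let $d_k=|x_{j_k}-x_{j_k}'|$. Our aim is to prove
\begin{equation}\label{goal}
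d_k\le C\e_kR+\Lambda^C\chi_k(z_{i_k})/N.
\end{equation}
Apply Lemma \ref{l:stab} on $[0,\bar t_k]$, where $\bar t_k=\min\{t_k,t_k'\}$, with $\Sigma$ the set of the $2m$ spheres. At time $\bar t_k$, the vectors $X_{j_k}-X_{i_k}$ of the two solutions differ by at most $C\e_kR+CW_k|t_k-t_k'|\le Ch_k$. Hence \eqref{tag} gives
\begin{equation}\label{dk}
d_k\le Ch_k+C(\me_{i_k}+\me_{j_k}).
\end{equation}
In particular, $d_k\la N^{-3/4}$ for every $k$.

At a given time, call a sphere \emph{fresh} if it has collided in neither solution, \emph{spent} if it has collided in both, and \emph{in transit} otherwise. We have shown the following.
\begin{itemize}
\item While $j$ is fresh, $|y_j|$ and the running integral of $|F_j-F_j'|$ are $\la N^{-3/4}$.
\item A transit lasts at most $2N^{-3/4}$.
\item On $[0,\bar t_k]$, every sphere $l$ satisfies $\sup|y_l|+D_l\la\e_{k-1}$. For spheres that are no longer fresh, this follows from Step 1 and the first bound in \eqref{all}.
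\end{itemize}
From now on $k$ is fixed, and integrals are taken over $[0,\bar t_k]$.

\smallskip\noindent{\bf Step 3 (Short-range terms).} By \eqref{far} and Lemma \ref{l:static}(a), $|\nu_i-\nu_i'|$ is bounded by a sum over $j$ of pair terms, plus $CL(a+a')/N$. By (G3), the integral of this last term is $\la N^{-3/2}$. Write $r=r_{ij}$ and $r'=r'_{ij}$. Every pair term is
\begin{equation}\label{sat}
\la\frac Rr\one_{r\le\ell}+\frac R{r'}\one_{r'\le\ell}.
\end{equation}
Let $i$ and $j$ be fresh, so that $|y_i-y_j|\la N^{-3/4}$. If $\min\{r,r'\}\le N^{-2/3}$, then both distances are at most $2N^{-2/3}$, and we use \eqref{sat}. Otherwise we use $|\nabla(\Phi-\Phi^\ell)(y)|\le C|y|^{-2}$, and the pair term is
\begin{equation}\label{mid}
\la N^{-3/4}\Big(\frac R{r^2}\one_{r\le\ell}+\frac R{r'^2}\one_{r'\le\ell}\Big)+N^{-1/3}|F_j-F_j'|\one_{r\le\ell}.
\end{equation}

We now sum over $j$, integrate in time, and take the norm in $\ell^2(\Sigma^c)$ with respect to $i$. We use $\|\cdot\|_2^2\le\|\cdot\|_1\|\cdot\|_\infty$, together with \eqref{all} and (G3).
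\begin{itemize}
\item The fresh pairs with $\min\{r,r'\}\le N^{-2/3}$ give a squared norm $\la N^{-1/3}N^{-3/4}$.
\item The first part of \eqref{mid} is at most $N^{-1/12}(n_i+n_i')$ after summation in $j$. It gives a squared norm $\la N^{-1/4}N^{-5/6}$.
\item The second part of \eqref{mid} is $\la N^{-13/12}$ for each $i$. Indeed, by the bound on $K^*$, the number of spheres that ever come within $\ell$ of $i$ is $\la1$.
\item The spheres $j$ that are not fresh give a norm $\la N^{-1}$, by \eqref{sat} and \eqref{special}.
\end{itemize}
Altogether, the short-range part of $\bar\sigma$ has norm $\la N^{-13/24}$.

\smallskip\noindent{\bf Step 4 (Proof of \eqref{goal}).} By \eqref{kernel}, the term of $\sigma_i$ associated with $l\in\Sigma$ is at most
\begin{equation}\label{long}
CL(G_{il}+G_{il}')(|y_i|+|y_l|)+CK_{il}|F_l-F_l'|.
\end{equation}
By Step 2, \eqref{all} and \eqref{special}, its time integral has norm $\la N^{-1/2}\e_{k-1}$ in $\ell^2(\Sigma^c)$. Since $N^{-1/24}\le\e_0$, Step 3 and \eqref{back} give
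\[
\|D\|_{\ell^2(\Sigma^c)}\la N^{-1/2}\e_{k-1}.
\]

Let $i\in\{i_k,j_k\}$. By the Cauchy--Schwarz inequality, \eqref{all} and \eqref{special}, the sum over $j\notin\Sigma$ in $\me_i$ is $\la\e_{k-1}/N$. We split the remaining term $\int(\bar t_k-t)\sigma_i\,dt$ according to the other sphere involved.

\emph{Fresh spheres.} The terms \eqref{long} contribute $\la N^{-1/2}N^{-3/4}$. For spheres other than the partner of $i$, Lemma \ref{l:sep} allows us to use \eqref{mid}. By \eqref{special}, their short-range terms contribute $\la N^{-13/12}$. The partner has relative speed at least $\Lambda^{-C}$, so it is within distance $\ell$ only when $\bar t_k-t\la N^{-1/2}$. By \eqref{sat} and \eqref{special}, it contributes $\la N^{-3/2}$.

\emph{Spheres in transit.} By Lemma \ref{l:sep}, their distance from $i$ exceeds $N^{-2/3}$. They contribute $\la N^{-1/3}N^{-3/4}$.

\emph{Spent spheres.} Let $l$ be spent. If its indicator in $\chi_k(z_i)$ vanishes, then $l$ stays at distance at least $\e_{k-1}^{1/4}$ from $i$ in both solutions. There is then no short-range term, and \eqref{long} contributes $\la\e_{k-1}^{1/2}/N$. Otherwise we bound the two solutions separately by \eqref{pair1} and \eqref{pair2}, with $w$ evaluated just after the collision of $l$. Since $w$ is at least the distance between $i$ and $l$ at that moment, the contribution is
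\[
\la N^{-1}\big(|\mx(\hat t_l;0,z_i)-\hat x_l|+\ell\big)^{-1}.
\]

We also know that $\me_i\la N^{-3/4}$. By the choice of labels, we conclude that
\[
\me_i\la N^{-1}\big(\e_{k-1}^{1/2}+\chi_k(z_{i_k})\big).
\]
As $\e_{k-1}^{1/2}=\e_k^{15}$, inserting this into \eqref{dk} proves \eqref{goal}.

\smallskip\noindent{\bf Step 5 (Summation).} Fix the labels, the classes, and all initial coordinates except $x_{j_1},\dots,x_{j_m}$. By \eqref{goal}, the volume of the set of possible values of these positions is at most
\[
\prod_{k=1}^mC\big(\e_kR+\Lambda^C\chi_k(z_{i_k})/N\big)^3.
\]
Multiplying the $k$-th factor by the number $C\e_k^{-2}\tau W_k/h_k$ of classes gives at most
\begin{equation}\label{factor}
C\tau W_k\big(R^2+\Lambda^C\e_k^{-2}N^{-2}\chi_k(z_{i_k})^2\big).
\end{equation}
The spatial density of $f$ is bounded, so $|x-\hat x_l|^{-5/2}$ is integrable against it. H\"older's inequality with exponents $5/4$ and $5$, together with \eqref{tube}, gives
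\[
\int_{|z|\le L}\chi_k(z)^2f_0(z)\,dz\la\e_{k-1}^{1/10}=\e_k^3.
\]
This holds uniformly in the data and classes of the earlier pairs. Hence the integral of \eqref{factor} against $f_0(z_{i_k})\sup_xf_0(x,v_{j_k})$, over $|z_{i_k}|,|v_{j_k}|\le L$, is at most $C\tau R^2+o(N^{-2})$.

We integrate in the order $k=m,\dots,1$, and sum over the at most $N^{2m}$ choices of labels. Since $NR$ is constant, this gives $(C\tau)^m+o(1)$. Finally, $|x_{j_m}|\le|x_{i_m}|+CW_m$. So the condition $|z_{i_m}|+|z_{j_m}|\ge A$ yields the additional factor $Ce^{-cA}$ in the first integration.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:short}]
Choose $\tau$ so small that the preceding arguments apply and that $C\tau\le1/2$ in Lemma \ref{l:count}. If $S$ exceeds $H$ on $[0,\tau]$, then
\[
\log(1+H)\le\int_0^{T_*}\frac{|\dot S|}{1+S_+}\,dt+\sum_{t_c\le T_*}|S(t_c^+)-S(t_c^-)|.
\]
By Lemma \ref{l:count}, outside an event of probability at most $C2^{-m}+Ce^{-cA}+o(1)$, there are fewer than $m$ collisions in $[0,T_*]$, and all colliding pairs have initial states of size at most $A$. By \eqref{jump} and Lemmas \ref{l:lines} and \ref{l:sep}, the sum is then at most $Cm(1+A)^{q+1}$. None of these constants depends on $H$. With Lemma \ref{l:ent} and Markov's inequality, we obtain
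\begin{equation}\label{tight}
\lim_{H\to\infty}\limsup_{N\to\infty}\Pp\Big(\sup_{[0,\tau]}S>H\Big)=0.
\end{equation}
Existence, the bounds on the trajectories, and the bound on the number of collisions now follow from \eqref{tight} and Lemmas \ref{l:lines} and \ref{l:count}. By \eqref{D1}, every measurable set $U_N$ satisfies
\[
\Pp(Z(t)\in U_N)\le e^Hf_t^{\otimes N}(U_N)+\Pp\Big(\sup_{[0,\tau]}S>H\Big).
\]
This proves contiguity.
\end{proof}

\section{Proof of Theorem \ref{t:main}: Mean-field limit}\label{s:main}

\subsection{Iteration in time}

Choose $\tau$ as in Proposition \ref{p:short}, with $T/\tau$ an integer. Convergence of probabilities to zero and boundedness in probability are both preserved under contiguity. Hence Proposition \ref{p:short} remains valid when the law of $Z(s)$ is only contiguous to $f_s^{\otimes N}$. Induction over the $T/\tau$ intervals proves (i) and the contiguity in (iii). It also shows that, with probability tending to one,
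\[
\max_i\sup_{t\le T}|Z_i(t)|\le CL,\qquad\max_i\int_0^T|F_i-\bar F_i|\,dt\le T\delta/\tau.
\]
Gr\"onwall's lemma gives the first estimate in (ii).

With probability tending to one, at most $\Lambda$ spheres collide. Therefore
\[
W_2\big(\mu^N_t,\mz(t;0,\cdot)\#\mu_0^N\big)\la N^{-1/2}.
\]
The flow is Lipschitz and transports $f_0$ to $f_t$, so the second estimate in (ii) follows.

Under $f_t^{\otimes N}$, Chebyshev's inequality gives $\int\varphi\,d(\mu^N_t-f_t)=O_P(N^{-1/2})$, and contiguity transfers this to $Z(t)$. Next let $\varphi_N$ be any functions of $k$ states with $|\varphi_N|\le1$. Their average over $\lfloor N/k\rfloor$ disjoint groups of spheres differs from $\int\varphi_Nf_t^{\otimes k}$ by a quantity tending to zero in probability. This holds under $f_t^{\otimes N}$, and hence for $Z(t)$. Taking expectations and using exchangeability proves convergence in total variation. This completes (iii).

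\subsection{Convergence of the fluid velocity}

By contiguity we may work under $f_t^{\otimes N}$ and on $\ma_t$. There $a=O_P(N^{-1/2})$, and $\|\zeta\|_2=O_P(1)$ by the proof of Lemma \ref{l:ent}. Since $u_N=Pu_F$, estimate \eqref{proj} and Sobolev's inequality give
\[
\|u_N-u_F\|_{L^6}\le CR^{1/2}La.
\]
The translates of $\Phi_R$ are uniformly bounded in $L^2(U)$. By \eqref{fluct} and Lemma \ref{l:static},
\[
\|u_F-u_{\bar F}\|_{L^2(U)}\le\frac CN\|F-\bar F\|_1\le\frac C{\sqrt N}\big(\|\zeta\|_2+La\big).
\]
Finally, $u_{\bar F}$ is an average of $N$ independent $L^2(U)$-valued variables with bounded second moment. By \eqref{oseen}, their mean is $u+O(R^2)$. Combining these three facts proves (iv). \qed

\section{Well-posedness of equations \eqref{VS} and \eqref{stokes}--\eqref{coll}}\label{s:wp}

\subsection{The particle system}

The following facts are classical for hard spheres \cite{Ale}, and the argument is the same here.

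\begin{lemma}\label{l:flow}
For almost every admissible datum, \eqref{stokes}--\eqref{coll} has a unique solution until the collision times accumulate, and all its collisions are binary and non-grazing. The map $Z(0)\mapsto Z(t)$ is injective. If $n$ collisions occur before time $t$, its Jacobian has modulus
\[
\alpha^{2n}\exp\Big(-\gamma\int_0^t\operatorname{tr}\mr\,ds\Big).
\]
Consequently \eqref{Sdot}--\eqref{D2} hold.
\end{lemma}

\begin{proof}
The matrix $\mr$ is smooth in $X$ on $\{r_{ij}>2R\}$, as one sees by moving the balls with volume-preserving diffeomorphisms. Thus \eqref{newton} is a smooth system with divergence $-\gamma\operatorname{tr}\mr$, and the energy bound prevents blow-up. Since $\alpha>0$, the collision law is invertible. It multiplies both velocity volume and the normal relative velocity by $\alpha$ in modulus. This gives injectivity and the Jacobian.

Grazing and multiple contacts form finitely many submanifolds of codimension at least two. By induction on the number of earlier collisions, the data that reach them form a null set.

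Between collisions, \eqref{VS} gives $\frac d{dt}\log f_t(Z_i)=3\gamma-\gamma\phi_i\cdot(F_i-\bar F_i)$. Together with the Jacobian, this yields \eqref{Sdot}, \eqref{jump} and \eqref{D1}. For \eqref{D2}, we change variables from the initial datum to the collision time and the state at that time. This produces the additional factor $|(v_i-v_j)\cdot\omega|\le|v_i-v_j|$.
\end{proof}

\subsection{The kinetic system}

Global existence for \eqref{VS} goes back to Hamdache \cite{Ham}; see also \cite{Hof,HS}. We recall the argument in the form that gives {\bf (H)}.

\begin{proposition}\label{p:wp}
Let $f_0\in C^1(\R^6)$ be a probability density with $0<f_0\le Ce^{-c|z|}$ and $|\nabla\log f_0|\le C\langle z\rangle^q$. Then for every $T>0$ there is a solution of \eqref{VS} satisfying {\bf (H)}.
\end{proposition}

\begin{proof}
If $u$ is bounded in $C^1_b$, the formula $f_t(z)=e^{3\gamma t}f_0(\mz(0;t,z))$ propagates the assumed bounds, with new constants. Given $f$, the fluid equation has a unique solution in $\mathcal H$ by the Lax--Milgram lemma, and this solution belongs to $C_b^1$. Since $\nabla f_0$ decays exponentially, the composition of these two maps is, for short times, a contraction in the uniform norm on a ball of $C^1_b$. The resulting solution continues as long as $\|u\|_{C^1_b}$ stays bounded.

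Let $m_k=\int|v|^kf\,dz$. The energy identity bounds $m_2$, and the fluid equation gives $\|\nabla u\|_{L^2}^2\le\kappa m_2/4$. Thus $u$ is bounded in $L^6$. Interpolation with the bound on $\|f\|_{L^\infty}$ gives
\[
\dot m_k\le Cm_{k-1}+C\|u\|_{L^{k+3}}m_k^{(k+2)/(k+3)}.
\]
Hence $m_3$ is bounded, and the source $\int(v-u)f\,dv$ is bounded in $L^1\cap L^{3/2}$. By \eqref{oseen}, $u$ is then bounded in $L^p$ for $6\le p<\infty$, so all moments are bounded. The source is therefore bounded in $L^1\cap L^4$, which bounds $u$ in $C^1_b$ on $[0,T]$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ale} R. K. Alexander, \emph{The infinite hard sphere system}, Ph.D. thesis, University of California, Berkeley, 1975.
\bibitem{All} G. Allaire, Homogenization of the Navier--Stokes equations in open sets perforated with tiny holes I, Arch. Ration. Mech. Anal. 113 (1990).
\bibitem{BDJ} D. Bresch, M. Duerinckx and P.-E. Jabin, A duality method for mean-field limits with singular interactions, arXiv:2402.04695.
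\bibitem{CC} J. A. Carrillo and Y.-P. Choi, Quantitative error estimates for the large friction limit of Vlasov equation with nonlocal forces, arXiv:1901.07204.
\bibitem{DGR} L. Desvillettes, F. Golse and V. Ricci, The mean-field limit for solid particles in a Navier--Stokes flow, J. Stat. Phys. 131 (2008).
\bibitem{DJ} M. Duerinckx and P.-E. Jabin, A duality method for mean-field limits with singular interactions: the 2D Vlasov--Poisson equation and fluctuations, arXiv:2608.04104.
\bibitem{FLR} F. Flandoli, M. Leocata and C. Ricci, The Vlasov--Navier--Stokes equations as a mean field limit, Discrete Contin. Dyn. Syst. Ser. B 24 (2019).
\bibitem{Gal} G. P. Galdi, \emph{An introduction to the mathematical theory of the Navier--Stokes equations}, 2nd ed., Springer, 2011.
\bibitem{Ham} K. Hamdache, Global existence and large time behaviour of solutions for the Vlasov--Stokes equations, Japan J. Indust. Appl. Math. 15 (1998).
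\bibitem{HJ} M. Hauray and P.-E. Jabin, Particle approximation of Vlasov equations with singular forces: propagation of chaos, Ann. Sci. \'Ec. Norm. Sup\'er. 48 (2015).
\bibitem{Hil} M. Hillairet, On the homogenization of the Stokes problem in a perforated domain, Arch. Ration. Mech. Anal. 230 (2018).
\bibitem{Hof} R. M. H\"ofer, The inertialess limit of particle sedimentation modeled by the Vlasov--Stokes equations, arXiv:1801.02333.
\bibitem{Hof2} R. M. H\"ofer, Convergence of the method of reflections for particle suspensions in Stokes flows, J. Differential Equations 297 (2021).
\bibitem{HMS} R. M. H\"ofer, A. Mecherbet and R. Schubert, Derivation of the monokinetic Vlasov--Stokes equations, preprint, 2025.
\bibitem{HS} R. M. H\"ofer and R. Schubert, Sedimentation of particles with very small inertia II: derivation, Cauchy problem and hydrodynamic limit of the Vlasov--Stokes equation, arXiv:2311.01891.
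\bibitem{Jab} P.-E. Jabin, Macroscopic limit of Vlasov type equations with friction, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 17 (2000).
\bibitem{JP} P.-E. Jabin and B. Perthame, Notes on mathematical problems on the dynamics of dispersed particles interacting through a fluid, in \emph{Modeling in applied sciences}, Birkh\"auser, 2000.
\bibitem{JW} P.-E. Jabin and Z. Wang, Mean field limit and propagation of chaos for Vlasov systems with bounded forces, J. Funct. Anal. 271 (2016).
\bibitem{RP} J. Rotne and S. Prager, Variational treatment of hydrodynamic interaction in polymers, J. Chem. Phys. 50 (1969).
\bibitem{Ser} R. J. Serfling, \emph{Approximation theorems of mathematical statistics}, Wiley, 1980.
\bibitem{SL} J. R. Smart and D. T. Leighton, Measurement of the hydrodynamic surface roughness of noncolloidal spheres, Phys. Fluids A 1 (1989).
\end{thebibliography}

\end{document}
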